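\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sa}{\mathcal{S}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\hat{\mathfrak{g}}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Lh}{\widehat{L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Gr}{Gr}
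\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cind}{c-Ind}

\begin{document}

\title[Transfer of supercuspidal supports]{Transfer of supercuspidal supports and cuspidal sheaves for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field with residue field $\mathbb{F}_q$, and let $G^*$ be its quasisplit inner form. We assume that $q-1$ has a prime divisor $\ell>\dim G+1$, which puts no restriction on $p$. We prove that cuspidal $\Fl$-sheaves on $\Bun_{G^*}$ have supercuspidal parameters. This is the mod $\ell$ form of a conjecture of Hamann--Hansen--Scholze and Takaya. We deduce that the Fargues--Scholze parameter of every irreducible complex representation of $G$ is induced from a supercuspidal parameter, attached to a supercuspidal representation of a Levi subgroup of $G^*$. Hence a packet of $G^*$ consists of supercuspidal representations exactly when its parameter is supercuspidal, and the image of the correspondence is a union of components of the stable Bernstein variety.
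\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a $p$-adic field with residue field $\mathbb{F}_q$, let $G$ be a connected reductive $F$-group, and let $G^*$ be its quasisplit inner form. For $G=\GL_r(D)$, Cohen \cite{Coh} constructs a morphism $\mf{T}$ from the Bernstein variety of $G$ to that of $G^*$, and uses it to transfer distributions. It sends a supercuspidal pair to the supercuspidal support of its Jacquet--Langlands transfer. This support can be read off from the Langlands parameter, because a representation of $\GL_n(F)$ is supercuspidal exactly when its parameter is irreducible on the Weil group $W_F$.

For other groups a supercuspidal representation can have a reducible parameter; the trivial representation of $D^\times$ already does. One expects that this never happens to a whole packet of $G^*$ (see \cite[\S3.5]{DR}). The smallest Levi subgroup through which a parameter factors should then always be visible on $G^*$.

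Fargues and Scholze \cite{FS} attach a semisimple parameter $\varphi_\pi$ to every irreducible representation $\pi$ of $G(F)$. Call a semisimple parameter \emph{supercuspidal} if it factors through no proper Levi subgroup of ${}^LG$. Their construction is compatible with parabolic induction, so a representation with supercuspidal parameter is supercuspidal. As far as we know, statements in the other direction have required an independent hold on $\varphi_\pi$. This comes from a known correspondence for inner forms of $\GL_n$ and for classical groups \cite{HKW,DvHKZ}, from Yu's construction for tame groups \cite{CF}, and from globalization over function fields \cite{GHS}.

We give an argument which is local, is uniform in $G$, and uses no classification of supercuspidal representations. It requires the following hypothesis. Let $Q$ be the finite quotient of $W_F$ which acts faithfully on $\Gh$.
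\begin{equation}\tag{H}
\text{There is a prime $\ell$ with } \ell\mid q-1,\quad \ell>\dim G_{\mathrm{ad}}+1,\quad \ell\nmid |Q|.
\end{equation}
Any prime divisor $\ell>\dim G+1$ of $q-1$ will do. By Zsigmondy's theorem, (H) holds for every $p$ once $q=p^f$ with $f\geq\max(7,\dim G+1)$. In particular $G$ may be exceptional or wildly ramified, and $p$ may be $2$.

\begin{theorem}\label{A}
Assume \textup{(H)}, and let $\pi$ be an irreducible smooth complex representation of $G(F)$. There are a Levi subgroup $L\subset G^*$ and a supercuspidal representation $\rho$ of $L(F)$ such that $\varphi_\rho$ is supercuspidal and $\varphi_\pi$ is the composite of $\varphi_\rho$ with ${}^LL\subset{}^LG$.
\end{theorem}

This is proved in section \ref{sectiontransfer}. For $G=\GL_r(D)$, the pair $(L,\rho)$ is the image under $\mf{T}$ of the supercuspidal support of $\pi$. Let $\mf{Y}$ be the variety of semisimple parameters of Haines \cite[\S5]{Hai}, and let $\mf{Z}^{st}=\C[\mf{Y}]$ be the stable Bernstein center. It is the same for $G$ and $G^*$, and it maps to the Bernstein centers $\mf{Z}(G)$ and $\mf{Z}(G^*)$ by \cite{FS}.

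\begin{cor}\label{B}
Assume \textup{(H)}, and let $\mf{Y}^+\subset\mf{Y}$ be the set of parameters of irreducible representations of $G^*(F)$.

a) A parameter $\varphi\in\mf{Y}^+$ is supercuspidal if and only if every irreducible representation of $G^*(F)$ with parameter $\varphi$ is supercuspidal.

b) The set $\mf{Y}^+$ is a union of connected components of $\mf{Y}$. It contains the parameters of all irreducible representations of all inner forms $G$.

c) The image of $\mf{Z}^{st}$ in $\mf{Z}(G^*)$ is the direct factor $\C[\mf{Y}^+]$ of $\mf{Z}^{st}$. The map $\mf{Z}^{st}\to\mf{Z}(G)$ factors through a homomorphism $\mf{T}:\C[\mf{Y}^+]\to\mf{Z}(G)$.
\end{cor}

For extended pure inner forms, Hansen \cite{Han} has constructed $\mf{T}$ without any hypothesis, and has shown that it respects matching of orbital integrals. What is new in c) is the description of its source.

These results come from a finer statement about the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. For quasisplit $G$, a sheaf on $\Bun_G$ is \emph{cuspidal} if all its proper geometric constant terms vanish. Hamann, Hansen and Scholze \cite[\S1.3]{HHS} and Takaya \cite{Tak} conjecture that cuspidal sheaves have supercuspidal parameters. Equivalently, the rest of the category should be generated by Eisenstein series. This is what allows induction on Levi subgroups in the categorical local Langlands conjecture. Hansen and Mann \cite{HM} establish it for groups where $\varphi_\pi$ agrees with a known correspondence. We prove it for all groups, with coefficients in $\Fl$.

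\begin{theorem}\label{C}
Let $G$ be quasisplit and let $\ell$ be as in \textup{(H)}. Every irreducible constituent of a cuspidal object of $D(\Bun_G,\Fl)$ has supercuspidal parameter. If $\pi$ is an irreducible $\Fl$-representation of $G_b(F)$ and the parameter of $i_{b!}\pi$ is not supercuspidal, then $i_{b!}\pi$ lies in the subcategory generated by Eisenstein series from proper parabolic subgroups.
\end{theorem}

This is proved in section \ref{sectioncuspidal}. Theorem \ref{A} would also follow from surjectivity of $\pi\mapsto\varphi_\pi$ for Levi subgroups, which is open; Theorem \ref{C} would not. We do not prove the conjecture with $\Ql$-coefficients, and we do not remove (H). See Remark \ref{limits}.

The proof uses the $\ell$-th roots of unity of $F$ in three ways. First, they force cuspidal $\Fl$-representations to be projective (section \ref{sectionprojective}). Second, they allow us to integrate the second Chern character of a $G$-bundle over the curve. This gives a class $d\in H^2(\Bun_G,\Fl)$, an analogue of the metaplectic class of \cite{BD}. We show that its second difference along two Hecke modifications is the class of a point times an operator of Casimir type (section \ref{sectionclass}). Since $d$ acts as zero on projective objects, the adjoint Hecke operator applied to a cuspidal sheaf can then have no $W_F$-invariants. Third, when $q\equiv1\bmod\ell$ the absence of invariants is unaffected by semisimplification. This excludes parameters like that of the Steinberg representation.

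The identity for $d$ is modelled on the relations of the degenerate affine Hecke algebra, and on the commutator relations for Hecke correspondences on an algebraic curve in \cite{BZSV,LW}. Primes as in (H) are the quasi-banal primes familiar for $\GL_n$ from \cite{CHT}.

\section{Notation}\label{sectionnotation}

Throughout, $\ell$ is a prime as in (H). The hypothesis passes to inner forms, to Levi subgroups, and to simply connected and adjoint groups. A finite subgroup of $\GL_n(\Z)$ has order prime to $\ell$ if $\ell>n+1$. In particular this holds for the Weyl group. Put $k=\Fl$, fix $\sqrt q\in\Zl$, and let $\Lambda$ be $k$ or $\Ql$. Representations are smooth, and \emph{cuspidal} means that all proper Jacquet modules vanish. We take ${}^LG=\Gh\rtimes Q$ and write $\g$ for the Lie algebra of $\Gh_{\mathrm{ad}}$.

Let $\Gamma$ be the absolute Galois group of $F$. As $q\equiv 1\bmod\ell$, Frobenius acts on the quotient $\Z_\ell(1)$ of inertia through a pro-$\ell$ group. Hence
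$$\Gamma=\Gamma'\rtimes\Gamma_\ell,$$
where $\Gamma'$ has pro-order prime to $\ell$ and $\Gamma_\ell\cong\Z_\ell\rtimes\Z_\ell$. A parameter $\varphi$ over $k$ has finite image, so it extends to $\Gamma$. We call it \emph{rigid} if $\g^{\varphi(\Gamma')}=0$. A rigid parameter is supercuspidal, since a proper Levi subgroup of ${}^LG$ has nonzero invariants in $\g$.

We use the following facts from \cite{FS}.

(a) The stack $\Bun_G$ has strata $i_b:\Bun_G^b\to\Bun_G$ for $b\in B(G)$. Sheaves on $\Bun_G^b$ are complexes of representations of $G_b(F)$. Each connected component contains exactly one basic stratum, which is open. For basic $b$ we have $\Bun_{G_b}\cong\Bun_G$. If $G$ is simply connected then $\Bun_G$ is connected.

(b) Representations $V$ of $\Gh$ act monoidally on $D(\Bun_G,\Lambda)$ by Hecke operators $T_V$. These preserve compact objects, and objects with admissible stalks. If $V$ is a representation of ${}^LG$, then $T_VA$ is $W_F$-equivariant, and so is a sheaf on $\Bun_G\times\Div^1$ \cite[IX.2]{FS}.

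(c) Excursion operators are central, commute with Hecke operators, and are defined over $\Z_\ell[\sqrt q]$. For irreducible $\pi$, their eigenvalues on $i_{b!}\pi$ define its parameter $\varphi$. For basic $b$ this is $\varphi_\pi$. The operator $A\to T_{V^*}T_VA\to A$ in which $\gamma\in W_F$ acts on $T_VA$ has eigenvalue $\tr(\varphi(\gamma)\mid V)$ \cite[IX.4, IX.5]{FS}.

(d) Parameters are compatible with twisting, with parabolic induction, and with restriction along maps inducing an isomorphism of adjoint groups. For nonbasic $b$, the parameter of $i_{b!}\pi$ is the image of that of an unramified twist of $\pi$ \cite[IX.0.5, IX.6.1, IX.7.2, IX.7.3]{FS}.

A \emph{constituent} of a sheaf $A$ is an irreducible subquotient $\pi$ of the cohomology of some $i_b^*A$. Its parameter is that of $i_{b!}\pi$. If the excursion operators act on $A$ by the scalars attached to $\varphi$, then all constituents of $A$ have parameter $\varphi$. We call $A$ \emph{weakly cuspidal} if $i_b^*A=0$ for nonbasic $b$, and $i_b^*A$ has cuspidal cohomology for basic $b$.

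For quasisplit $G$, let $\Phi_\Lambda(G)$ be the set of parameters of irreducible representations of the groups $G_b(F)$ with $b$ basic. We say that $\varphi$ \emph{comes from} a standard Levi subgroup $M$ if it is the image of an element of $\Phi_\Lambda(M)$.

\begin{lemma}\label{noLevi}
Let $G$ be quasisplit, let $b$ be basic, and let $\pi$ be an irreducible representation of $G_b(F)$ such that $\varphi_\pi$ comes from no proper Levi subgroup. Then $T_Vi_{b!}\pi$ is weakly cuspidal for all $V$. If $\Lambda=\Ql$, then $\varphi_\pi$ is the parameter of a supercuspidal representation of $G(F)$.
\end{lemma}

\begin{proof}
All constituents of $T_Vi_{b!}\pi$ have parameter $\varphi_\pi$. The groups $G_{b'}$ with $b'$ nonbasic, and the proper Levi subgroups of the $G_{b'}$ with $b'$ basic, all have the form $M_{b''}$ with $M\neq G$ and $b''$ basic in $M$. By (d), every constituent is therefore cuspidal and lies on a basic stratum. The cohomology of each stalk is admissible, hence is a union of representations of finite length \cite[II.5.10]{Vig}. This proves the first claim.

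For the second, choose an irreducible $V$ whose central character moves the component of $b$ to the component of the trivial bundle. The sheaf $T_Vi_{b!}\pi$ is nonzero, because $i_{b!}\pi$ is a retract of $T_{V^*}T_Vi_{b!}\pi$. Any constituent of it will do.
\end{proof}

\section{Cuspidal representations modulo $\ell$}\label{sectionprojective}

In this section $G$ is semisimple and simply connected, and the coefficient field is $k$. We show that cuspidal representations behave as they do in characteristic zero, although $\ell$ may divide the pro-order of $G(F)$.

\begin{lemma}\label{centralizer}
If $s\in G(F)$ has order $\ell$, then $Z_G(s)$ is a Levi factor of a proper parabolic $F$-subgroup.
\end{lemma}

\begin{proof}
The group $M=Z_G(s)$ is connected and reductive. Let $T\subset M$ be a maximal $F$-torus and let $\zeta\in F^\times$ have order $\ell$. The Weyl group of $M$ and the image of $\Gamma$ generate a finite group $\Delta$ of automorphisms of $X_*(T)$. Its order is prime to $\ell$, and it fixes $s\in T[\ell]\cong X_*(T)/\ell$. Hence $s=\lambda(\zeta)$ for some nonzero $\lambda\in X_*(T)^\Delta$. This cocharacter is $F$-rational and central in $M$, so $M\subset Z_G(\lambda)\subset Z_G(s)=M$.
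\end{proof}

\begin{lemma}\label{locallyfree}
A cuspidal representation $\pi$ is projective over $k[S]$ for every finite $\ell$-subgroup $S\subset G(F)$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. Choose $s$ of order $\ell$ in the center of $S$, and a parabolic subgroup $Z_G(s)U$ as in Lemma \ref{centralizer}. Then $U(F)$ is an increasing union of $S$-stable compact open pro-$p$ subgroups $U_n$, on which $s$ has no nontrivial fixed point. As $\ell\neq p$, the same holds for each finite $S$-stable quotient of $U_n$. An $s$-stable conjugacy class in such a quotient has $p$-power order, so it contains a fixed point and is trivial. By Brauer's permutation lemma, $s$ fixes no nontrivial irreducible representation $\tau$ of $U_n$.

Thus the stabilizer $S_\tau$ is a proper subgroup of $S$. The $\tau$-isotypic part of $\pi$ is an $S_\tau$-stable direct summand, so it is projective over $k[S_\tau]$. The sum $\pi_n$ of all the nontrivial isotypic parts is a sum of modules induced from these, so it is projective over $k[S]$. Since the Jacquet module $\pi_U$ vanishes, $\pi=\bigcup\pi_n$. Hence $\pi$ is flat over $k[S]$, and therefore projective.
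\end{proof}

\begin{proposition}\label{projective}
Every irreducible cuspidal representation $\pi$ of $G(F)$ is projective. Every cuspidal representation is semisimple.
\end{proposition}

\begin{proof}
The Schneider--Stuhler resolution of $\pi$ is available over $k$ \cite{SS,MS}. It is finite, and its terms are finite sums of representations $\cind_K^{G(F)}\pi^{K'}$, with $K$ parahoric and $K'\subset K$ open, normal and pro-$p$. The space $\pi^{K'}$ is a finite-dimensional $K$-stable direct summand of $\pi$. By Lemma \ref{locallyfree} it is projective over a Sylow $\ell$-subgroup of $K$, hence over $K/K'$. So $\pi$ has finite projective dimension $n$, and it has a resolution $P_n\to\cdots\to P_0$ by finitely generated projectives.

Suppose that $n>0$. Write $P^*=\Hom_{G(F)}(P,C_c^\infty(G(F)))$, and let $E$ be the cokernel of $P_{n-1}^*\to P_n^*$. For any representation $Y$ we have
$$\Hom_{G(F)}(E,Y)=\ker\big((P_n\otimes Y)_{G(F)}\to(P_{n-1}\otimes Y)_{G(F)}\big).$$
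For $Y=C_c^\infty(G(F))$ this is $\ker(P_n\to P_{n-1})=0$. In general its dual is $\Ext^n(\pi,Y^\vee)$. By Frobenius reciprocity this vanishes when $Y$ is parabolically induced from a proper Levi subgroup.

Every irreducible representation embeds in a $Y$ of one of these two kinds, according as it is cuspidal or not \cite[II.2]{Vig}. So the finitely generated representation $E$ has no irreducible quotient, and $E=0$. Then $P_n\to P_{n-1}$ is split injective, contrary to the definition of $n$.

All irreducible subquotients of a cuspidal representation are cuspidal, hence projective. This implies the second claim.
\end{proof}

In particular, a weakly cuspidal object of $D(\Bun_G,k)$ is a direct sum of shifts of sheaves $i_{1!}\pi$, with $\pi$ irreducible and projective.

\section{A characteristic class on $\Bun_G$}\label{sectionclass}

\subsection{Constructing $d$}

All cohomology in this section has coefficients in $k$. We trivialize Tate twists by a primitive $\ell$-th root of unity of $F$. By local duality $H^2(W_F,k)$ is then one-dimensional.

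For a small v-stack $Y$ over $\overline{\mathbb{F}}_q$, let $X_Y=(Y\times_{\mathbb{F}_q}\Spd F)/\mathrm{Frob}_Y$ be the relative curve. Dividing by the other partial Frobenius gives $Y\times\Div^1$. Absolute Frobenius acts trivially on \'etale sites, so these two quotients have the same cohomology. By \cite[IV.7.1]{FS} we obtain
$$H^*(X_Y)=H^*(Y)\otimes H^*(W_F,k),$$
naturally in $Y$. Taking the component along $H^2(W_F,k)$ defines
$$\textstyle\int:H^{n+2}(X_Y)\to H^n(Y).$$
Vector bundles on $X_Y$ have Chern classes, defined by the Kummer sequence and the projective bundle formula. Since $\ell$ is odd, we also have the additive class $\ch_2=\frac12c_1^2-c_2$. For a $G$-bundle $\E$ on $X_Y$ put
$$\textstyle d(\E)=\int\ch_2(\ad\E)\in H^2(Y).$$
The universal bundle gives $d\in H^2(\Bun_G)$. It acts on each sheaf by a natural map $A\to A[2]$.

Let $C$ be the completed algebraic closure of $F$, and put $Z=\Div^1\times\Spd C$. It is proper and cohomologically smooth of dimension one over $\Spd C$ \cite[II.1.21]{FS}. Let $x:\Spd C\to Z$ be its canonical point, and let $y$ be the tautological divisor on $X_Z$.

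\begin{lemma}\label{classes}
a) The class $\eta=c_1(\Oh(1))$ comes from a generator of $H^2(W_F,k)$. We normalize $\int\eta=1$.

b) The class $\beta=\int\eta\,c_1(\Oh(y))\in H^2(Z)$ is nonzero.

c) The Gysin map $x_*k\to k[2]$ defines a nonzero class $[x]\in H^2(Z)$.
\end{lemma}

\begin{proof}
a) The bundle $\Oh(1)$ is obtained from the Frobenius $\Z$-cover of the curve through a uniformizer $\varpi$. So up to sign $\eta$ is the cup product of the unramified class with the Kummer class of $\varpi$. This is a generator.

b) By \cite[II.2.4]{FS}, $\Oh(y)$ is the twist of $\Oh(1)$ by the Lubin--Tate $F^\times$-torsor on $Z$. Up to sign this torsor is classified by the reciprocity map $W_F\to F^\times$. Hence $\pm\beta$ is the pullback to $W_F$ of the extension
$$1\to\mu_\ell\to\{z\in C^\times:z^\ell\in F^\times\}\to F^\times\to1.$$
If $\beta$ vanished, this extension would split, because $W_F^{\mathrm{ab}}=F^\times$. It does not split over the $\ell$-power roots of unity of $F$.

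c) The dualizing complex of $Z$ is $\mathcal{L}[2]$ for a local system $\mathcal{L}$ of rank one. Since $H^0(Z,\mathcal{L})=H^2(Z)^*\neq0$, it is trivial. The trace map then sends $[x]$ to $1$.
\end{proof}

Let $N$ and $N'$ be sheaves on a stack over $Z$, and let $u:N_x\to N_x'$ be a map of their fibers at $x$. We write $\cl_x(u)$ for the composite
$$N\to N\otimes x_*k\xrightarrow{u}N'\otimes x_*k\to N'[2].$$

\subsection{Compatibility between $d$ and Hecke operators}

Let $G$ be semisimple and simply connected. Let $V$ be a simple factor of $\g$, and put $V'=\g$. We consider modifications $\E_0\dashrightarrow\E_2$ bounded by $V$ at the fixed point $x$ and by $V'$ at the moving point $y$. They form a stack $H$ over $Z$, which carries the Satake sheaf $\Sa$ of $V\boxtimes V'$.

There are proper maps $H_1\to H$ and $H_1'\to H$, which are isomorphisms over $Z\smallsetminus x$. Here $H_1$ classifies chains $\E_0\dashrightarrow\E_1\dashrightarrow\E_2$ with the first step at $x$, and $H_1'$ classifies chains $\E_0\dashrightarrow\E_1'\dashrightarrow\E_2$ with the first step at $y$. By the definition of fusion \cite[VI.9]{FS}, $\Sa$ is the pushforward of the twisted product of Satake sheaves from either one. So the classes $d(\E_0)$, $d(\E_1)$, $d(\E_1')$ and $d(\E_2)$ define maps
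$$d_0,\ d_1,\ d_1',\ d_2:\Sa\to\Sa[2].$$

\begin{proposition}\label{relation}
There is $\Omega\in\End_{\Gh}(V\otimes V')$ such that
\begin{equation}\label{eqrelation}
d_0-d_1-d_1'+d_2=\cl_x(\Omega).
\end{equation}
Moreover, the map of $\Gh$-modules
$$a:\g\to\End(V),\qquad a(X)=\tr_{V'}\big(\Omega\circ(1\otimes\ad X)\big)$$
is split injective on $V$ and is zero on the other simple factors.
\end{proposition}

\begin{proof}
Let $G'$ be the quasisplit inner form of $G_{\mathrm{ad}}$. The stacks, the sheaf and the classes are all pulled back along $\Bun_G\to\Bun_{G_{\mathrm{ad}}}\cong\Bun_{G'}$; see the proof of \cite[IX.6.1]{FS}. So we may work over one connected component of $\Bun_{G'}$.

\emph{Step 1: the left side of \eqref{eqrelation} vanishes over $Z\smallsetminus x$.} Write $\V_0,\V_1,\V_1',\V_2$ for the four adjoint bundles. They have trivial determinant. When $x$ and $y$ are disjoint and $n$ is large, there is an exact sequence
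$$0\to\V_0(-nx-ny)\to\V_1(-ny)\oplus\V_1'(-nx)\to\V_2\to0.$$
It shows that $\ch_2\V_0-\ch_2\V_1-\ch_2\V_1'+\ch_2\V_2$ is a multiple of $c_1(\Oh(x))c_1(\Oh(y))$. This product vanishes, by the exact sequence $0\to\Oh(-x-y)\to\Oh(-x)\oplus\Oh(-y)\to\Oh\to0$.

\emph{Step 2: existence of $\Omega$.} Let $i:H_x\to H$ be the fiber at $x$. By Step 1, the left side of \eqref{eqrelation} factors through $i_*i^!\Sa[2]$. Since $\Sa$ is universally locally acyclic over $Z$, the Gysin map identifies this with $i_*i^*\Sa$. So \eqref{eqrelation} holds for some endomorphism $\Omega$ of the Satake sheaf $i^*\Sa$ of $V\otimes V'$.

Locally for the v-topology on $\Bun_{G'}$, the stack $H_x$ is a product $Y\times\Gr^{\leq}$, where $\Gr^{\leq}$ is a bounded part of the affine Grassmannian over $C$. There $i^*\Sa$ is pulled back from $\Gr^{\leq}$. Local acyclicity and properness give
$$R\Hom(i^*\Sa,i^*\Sa)=R\Gamma(Y,k)\otimes R\Hom_{\Gr^{\leq}}(i^*\Sa,i^*\Sa).$$
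The second factor lies in degrees $\geq0$, and its $H^0$ is $\End_{\Gh}(V\otimes V')$ \cite[VI.7.2, VI.11.1]{FS}. By descent, $\Omega$ is a locally constant function with values in this algebra. It is constant on our component.

\emph{Step 3: a matrix coefficient of $\Omega$.} Let $T\subset B\subset G'$ be a maximal torus and a Borel subgroup over $F$. As $B(T)\to\pi_1(G')_\Gamma$ is onto, our component contains a bundle $\E_0$ induced from a $T$-bundle $\mathcal{T}$ on $X_C$. We restrict to the fiber of $H$ over $\E_0$.

Now apply the constant term functor. That is, restrict to the locus $\Gr_B$ of modifications of $B$-bundles, push forward to $Z$ with compact supports, and shift by the degree. Here a modification of type $\nu\in X_*(T)$ has degree $\langle2\rho,\nu\rangle$. This is the fiber functor of the Satake category \cite[VI.7.10, VI.9.6]{FS}, so it takes $\Sa$ to the local system $V\otimes V'$ on $Z$. The group $W_F$ acts on $V'$ by pinned automorphisms, since the cyclotomic character is trivial.

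Let $\mu$ be the lowest weight of $V$. Among the modifications at $x$ bounded by $V$, exactly one has the minimal degree $\langle2\rho,\mu\rangle$. Consider the loci
$$Y_1\subset H_1\times_H\Gr_B,\qquad Y_1'\subset H_1'\times_H\Gr_B$$
on which the step at $x$ is this one. An upper bound on the degree of the first step is a closed condition \cite[VI.3.1]{FS}, and the total degree is locally constant on $\Gr_B$. So $Y_1$ is closed and $Y_1'$ is open.

Each of them is a space of $B$-modifications at $y$ alone, and so has compactly supported cohomology $V_\mu\otimes V'$. We obtain maps of local systems
$$V_\mu\otimes V'\xrightarrow{\ \iota\ }V\otimes V'\xrightarrow{\ r\ }V_\mu\otimes V',$$
with $\iota$ coming from $Y_1'$ and $r$ from $Y_1$. Over $Z\smallsetminus x$ they are the inclusion and the projection of the weight space. Hence they are so everywhere. By construction $r$ intertwines $d_0,d_1,d_2$ with their restrictions to $Y_1$, and $\iota$ intertwines $d_1'$ with its restriction to $Y_1'$.

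Let $F'$ be the splitting field of $T$. Its Galois group $Q'$ has order prime to $\ell$. Let $Z'\to Z$ be the corresponding cover, and let $\eta',\beta'$ be the classes of Lemma \ref{classes} for $F'$. Over $Z'$ the spaces $Y_1$ and $Y_1'$ decompose according to the type $\lambda$ of the step at $y$. By additivity of $\ch_2$, the value of $d$ on a $B$-bundle depends only on the induced $T$-bundle. Thus $r(d_0-d_1-d_1'+d_2)\iota$ acts on $V_\mu\otimes V'_\lambda$ by the class
$$e_\lambda=d(\mathcal{T})-d(\mathcal{T}(\mu x))-d(\mathcal{T}(\lambda y))+d(\mathcal{T}(\mu x+\lambda y))\in H^2(Z').$$

We compute it on the curve of $F'$. There the adjoint bundle of $\mathcal{T}(\mu x+\lambda y)$ is the sum of a trivial bundle and of line bundles indexed by the roots $\alpha$. Put $\bar\mu=\sum_{\sigma\in Q'}\sigma\mu$. Up to a common sign, the two modifications change the Chern class of the line bundle of $\alpha$ by
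$$\langle\alpha,\bar\mu\rangle\eta'\qquad\text{and}\qquad\sum_{\sigma\in Q'}\langle\alpha,\sigma\lambda\rangle\,c_1(\Oh(\sigma y)).$$
The second difference of $\ch_2$ is the sum over $\alpha$ of the products of these two classes. Integration over the curve of $F'$ is $Q'$-invariant, and on classes pulled back from the curve of $F$ it equals $|Q'|\int$. Therefore
$$e_\lambda=(\bar\mu,\lambda)\,\beta',\qquad\text{where }(\nu,\nu')=\sum_\alpha\langle\alpha,\nu\rangle\langle\alpha,\nu'\rangle.$$

View $2\rho$ as an element $t\in\g$. It is $Q'$-invariant, so $\ad t$ is an endomorphism of the local system $V'$. Apply $r(-)\iota$ to \eqref{eqrelation}, compose with $\ad t$, and take the trace. The right side gives $a(t)_{\mu\mu}[x]\in H^2(Z)$, where $a(t)_{\mu\mu}$ is the matrix coefficient on $V_\mu$. The pullback of this class to $Z'$ is therefore $\beta'$ times
$$\sum_\lambda\langle2\rho,\lambda\rangle(\bar\mu,\lambda)=|Q'|\Big\langle2\rho,\sum_\lambda(\mu,\lambda)\lambda\Big\rangle=|Q'|\cdot4mh^\vee\hat h^\vee\cdot\langle2\rho,\mu\rangle.$$
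The sums run over the coroots. The numbers $h^\vee$ and $\hat h^\vee$ are the dual Coxeter numbers of the simple factor containing $\mu$ and of its dual, and $m\leq3$ is its lacing number. Also $\langle2\rho,\mu\rangle=-2(h-1)$, where $h$ is its Coxeter number. By (H) all these factors are prime to $\ell$. Since $\beta'\neq0$, we conclude that $a\neq0$.

\emph{Step 4.} The other simple factors of $\Gh$ act trivially on $\End(V)$, so $a$ kills their Lie algebras. By (H), all dominant weights of $V\otimes V^*$ lie in the closure of the lowest alcove. Hence $V$ is irreducible and $\End(V)$ is semisimple \cite[II.5.6, II.2.14]{Jan}. The nonzero map $a|_V$ is thus split injective.
\end{proof}

\section{Parameters of cuspidal sheaves}\label{sectioncuspidal}

\subsection{Rigidity}

We now combine Propositions \ref{projective} and \ref{relation}. The coefficient field is $k$. We identify sheaves on $\Bun_G$ and on $\Bun_G\times\Spd C$, by \cite[V.2.3]{FS}.

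\begin{theorem}\label{rigid}
Let $G$ be any connected reductive group satisfying \textup{(H)}. Suppose that $A$, $T_{\g}A$ and $T_{\g\otimes\g}A$ are weakly cuspidal. Then every constituent of $A$ has rigid parameter.
\end{theorem}

\begin{proof}
Let $\pi$ be a constituent of $A$ on the basic stratum $b$. Let $G_0$ be the simply connected cover of the derived group of $G_b$. Pullback along $\Bun_{G_0}\to\Bun_G$ preserves weakly cuspidal sheaves, and it commutes with $T_{\g}$ by the proof of \cite[IX.6.1]{FS}. By Proposition \ref{projective}, $\pi|_{G_0(F)}$ has an irreducible summand $\pi_0$, and a shift of $i_{1!}\pi_0$ is a summand of the pullback of $A$. By (d), $\varphi_\pi$ is rigid if $\varphi_{\pi_0}$ is. So we may assume that $G$ is semisimple and simply connected, and that $A=i_{1!}\pi$. Then $A$ is compact.

\emph{Step 1: the class $d$ acts as zero.} Let $N$ be a $W_F$-equivariant, weakly cuspidal sheaf, viewed on $\Bun_G\times Z$. For an irreducible cuspidal $\sigma$, put $N_\sigma=R\Hom_{G(F)}(\sigma,N)\in D(Z,k)$. As $\sigma$ is projective, $N_\sigma$ is a summand of the invariants of $N$ under an open pro-$p$ subgroup. So it is a complex of $W_F$-modules, and its formation commutes with restriction to $x$. The evaluation map
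\begin{equation}\label{split}
\bigoplus_\sigma i_{1!}\sigma\boxtimes N_\sigma\to N
\end{equation}
is an isomorphism at $x$, hence is an isomorphism. Since $\Ext^2(\sigma,\sigma)=0$, the class $d$ acts as zero on $N$.

Let $V$ and $V'$ be as in Proposition \ref{relation}. Applying the kernel $\Sa$ to $A$ gives the sheaf
$$M=T_{V'}T_VA=T_VT_{V'}A$$
on $\Bun_G\times Z$. The maps $d_0,d_1,d_1',d_2$ act on $M$ through the action of $d$ on $A$, $T_VA$, $T_{V'}A$ and $M$ respectively. All four are zero. By \eqref{eqrelation},
\begin{equation}\label{zero}
\cl_x(\Omega)=0:M\to M[2].
\end{equation}

\emph{Step 2: $T_{\g}A$ has no invariants.} Let $A'\in D(\Bun_G,k)$, and let $f:A'\boxtimes k\to T_{\g}A$ be a map on $\Bun_G\times Z$. We claim that its fiber $f_x$ is zero.

Consider the composite
\begin{align*}
T_VA'\boxtimes k&\xrightarrow{\ f\ }T_VT_{\g}A\xrightarrow{\ \ad\ }T_VT_{V'^*\otimes V'}A\\
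&\xrightarrow{\cl_x(\Omega)}T_VT_{V'^*\otimes V'}A[2]\xrightarrow{\ \tr\ }T_VA\boxtimes k[2].
\end{align*}
Here $T_V$ acts at $x$ and the other Hecke operators act at $y$. The third arrow is $T_{V'^*}$ applied to \eqref{zero}, so the composite vanishes.

On the other hand, the composite is $u\boxtimes[x]$, where $u:T_VA'\to T_VA$ is the corresponding composite of fibers at $x$. As $[x]\neq0$, we get $u=0$. Under adjunction, $u$ becomes
$$A'\xrightarrow{f_x}T_{\g}A\xrightarrow{\ a\ }T_{\End(V)}A.$$
By Proposition \ref{relation}, the component of $f_x$ in $T_VA$ vanishes. This holds for every simple factor $V$, so $f_x=0$.

\emph{Step 3: conclusion.} Put $N=T_{\g}A$. It is compact, so in \eqref{split} the cohomology $\bigoplus_{\sigma,j}H^j(N_\sigma)$ is finite-dimensional. Choose a finite quotient of $\Gamma$ through which this representation and $\varphi_\pi$ factor. Let $\varepsilon$ be the idempotent of its group algebra which averages over the image of $\Gamma'$.

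Suppose that $\varphi_\pi$ is not rigid. By (c), the excursion operator in which $\varepsilon$ acts on $N_x$ is the scalar $\dim\g^{\varphi_\pi(\Gamma')}$. This integer lies strictly between $0$ and $\ell$. So $\varepsilon$ is nonzero on $N_x$, and $H^j(N_\sigma)^{\Gamma'}\neq0$ for some $\sigma$ and $j$. Take $j$ minimal for this $\sigma$.

For a finite-dimensional $W_F$-module $E$ over $k$ we have $R\Gamma(Z,E)=R\Gamma(\Gamma_\ell,E^{\Gamma'})$. This vanishes if $E^{\Gamma'}=0$. Otherwise its $H^0$ is nonzero, because $\Gamma_\ell$ is a pro-$\ell$ group. It follows that
$$H^j(Z,N_\sigma)=H^j(N_\sigma)^{W_F}\neq0.$$
A nonzero class gives a map $f:i_{1!}\sigma[-j]\boxtimes k\to N$ with $f_x\neq0$. This contradicts Step 2.
\end{proof}

\subsection{Constant terms and Hecke operators}

Let $G$ be quasisplit. For a parabolic subgroup $P=MU$ we have maps
$$\Bun_M\xleftarrow{\ \mf{q}\ }\Bun_P\xrightarrow{\ \mf{p}\ }\Bun_G,$$
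and up to a twist $\Eis_{P!}=\mf{p}_!\mf{q}^*$. Let $D^{\Eis}$ be the subcategory generated under colimits by the images of these functors for $P\neq G$. The cuspidal sheaves form its right orthogonal, and they are weakly cuspidal \cite[\S1.3]{HHS}.

The next lemma is a weak form of the compatibility with Hecke operators announced in \cite{HHS}. We include the standard argument.

\begin{lemma}\label{stable}
Hecke operators preserve cuspidal sheaves.
\end{lemma}

\begin{proof}
Since $T_{V^*}$ is right adjoint to $T_V$, it suffices to show that $T_V\mf{p}_!\mf{q}^*K\in D^{\Eis}$ for $K\in D(\Bun_M,k)$. By base change, this sheaf is pushed forward from a bounded part of $\Bun_P\times_{\Bun_G}\Hck_G$, where $\Hck$ denotes the Hecke stack at $x$. By \cite[VI.3.1]{FS}, that stack has a finite stratification by parts of $\Hck_P$ of fixed degree. So our sheaf has a finite filtration with graded pieces $\mf{p}_!K'$, where $K'$ is pushed forward along
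$$\Hck_P\xrightarrow{\ g\ }\Hck_M\times_{\Bun_M}\Bun_P\to\Bun_P.$$

The sheaf being pushed forward is the tensor product of the restricted Satake sheaf $\Sa_V$ with a sheaf pulled back from $\Hck_M$. The map $g$ is a base change of $[L^+P\backslash\Gr_P]\to[L^+P\backslash\Gr_M]$. Since $L^+U$ is pro-unipotent and acts trivially on $\Gr_M$, sheaves on $[L^+P\backslash\Gr_M]$ come from $[L^+M\backslash\Gr_M]$ \cite[VI.4.1]{FS}. Hence $g_!\Sa_V$ is also pulled back from $\Hck_M$. By the projection formula and base change, $K'$ lies in the image of $\mf{q}^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{stable}, a cuspidal sheaf satisfies the hypothesis of Theorem \ref{rigid}. This gives the first statement.

For the second, choose a triangle $A'\to i_{b!}\pi\to A''$ with $A'\in D^{\Eis}$ and $A''$ cuspidal. Then $\End(A'')=\Hom(i_{b!}\pi,A'')$. So the excursion operators act on $A''$ by the same scalars as on $i_{b!}\pi$. By the first statement $A''$ has no constituent, and hence is zero.
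\end{proof}

\section{Transfer of supercuspidal supports}\label{sectiontransfer}

\subsection{Lifting to characteristic zero}

Let $G$ be quasisplit. We call a semisimple parameter $\varphi$ over $\Ql$ a \emph{lift} of a semisimple parameter $\bar\varphi$ over $k$ if its excursion eigenvalues lie in $\Zl$ and reduce to those of $\bar\varphi$.

\begin{lemma}\label{lift}
Every element of $\Phi_k(G)$ has a lift in $\Phi_{\Ql}(G)$.
\end{lemma}

\begin{proof}
Let $\bar\pi$ be an irreducible $k$-representation of $G_b(F)$, and choose an open pro-$p$ subgroup $K$ with $\bar\pi^K\neq0$. Let $\mathcal{H}$ be the Hecke algebra of $K$ over $\Z_\ell[\sqrt q]$, and let $\mathcal{Z}$ be its center. By \cite{DHKM2}, $\mathcal{Z}$ is of finite type and $\mathcal{H}$ is finite over $\mathcal{Z}$.

As $\mathcal{Z}$ is flat over $\Z_\ell$, the character $\mathcal{Z}\to k$ of $\bar\pi$ lifts to $\mathcal{Z}\to\Zl$. As $\mathcal{H}$ is a finite faithful $\mathcal{Z}$-module, this lift is the character of an irreducible $\Ql$-representation. The excursion operators act on both representations through $\mathcal{Z}$.
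\end{proof}

\begin{lemma}\label{twist}
Let $L\subset G$ be a standard Levi subgroup. Let $\bar\varphi$ be a rigid parameter for $L$, and let $\varphi'$ be a lift of it to ${}^LL$. Then every lift $\varphi$ of the image of $\bar\varphi$ in ${}^LG$ is conjugate to $z\varphi'$, for a continuous homomorphism $z$ from $W_F$ to $S=(Z(\Lh)^Q)^\circ$. The parameter $z\varphi'$ is supercuspidal for $L$.
\end{lemma}

\begin{proof}
Both $\varphi$ and $\varphi'$ have finite image on inertia, and send Frobenius to a semisimple element whose eigenvalues are units. So they extend to $\Gamma$, their images consist of semisimple elements, and $\Gamma'$ has finite image. Homomorphisms from a finite group of order prime to $\ell$ are determined up to conjugacy by their reductions \cite[Appendix A]{DHKM1}. We may therefore assume that $\varphi$ and $\varphi'$ have the same restriction $\psi$ to $\Gamma'$. Note that $\Gamma'$ maps onto $Q$, while $\Gamma_\ell$ maps trivially to $Q$.

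Let $R$ be the centralizer of $\psi$ in $\Gh$, and put $R_L=R\cap\Lh$. By rigidity, $\psi$ has no invariants in the Lie algebra of $\Lh_{\mathrm{ad}}$. Hence $R_L^\circ=S$. Since $Z_{\Gh}(S)=\Lh$, the torus $S$ is maximal in the reductive group $R^\circ$.

The group $\varphi(\Gamma_\ell)$ normalizes $R^\circ$. It has a dense metacyclic subgroup, so it normalizes a maximal torus of $R^\circ$ by the theorem of Borel and Mostow \cite[II.5.16]{SpSt}. After conjugating $\varphi$ by $R^\circ$, we may take this torus to be $S$. Now $N_{\Gh}(S)/\Lh$ is a subquotient of the Weyl group, so its order is prime to $\ell$. Hence $\varphi(\Gamma_\ell)\subset\Lh$, and $z=\varphi\varphi'^{-1}$ is a cocycle of $\Gamma_\ell=\Gamma/\Gamma'$ with values in $R_L$.

We claim that $R_L/S$ has order prime to $\ell$. It suffices to show that every $s\in R_L$ of $\ell$-power order lies in $S$. As in Lemma \ref{centralizer}, $s$ lies in the connected center $D$ of $Z_{\Lh}(s)^\circ$, because the Weyl group of that centralizer has order prime to $\ell$. The group $\psi(\Gamma')$ normalizes $D$, fixes $s$, and has order prime to $\ell$. So $s\in(D^{\psi(\Gamma')})^\circ\subset S$, which proves the claim.

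It follows that $H^1(\Gamma_\ell,R_L/S)$ is trivial. After conjugating $\varphi$ by $R_L$, the cocycle $z$ takes values in $S$. It is then a homomorphism, as $S$ is central in ${}^LL$. Finally $z\varphi'$ restricts to $\psi$ on $\Gamma'$, so it is supercuspidal for $L$.
\end{proof}

\subsection{Supercuspidal supports and Bernstein centers}

\begin{proof}[Proof of Theorem \ref{A}]
Complex parameters do not depend on the auxiliary prime \cite{Sch}. So we may compute them over $\Ql\cong\C$, with $\ell$ as in (H).

Suppose first that $G=G^*_b$ with $b$ basic. By (d) we may pass to the supercuspidal support of $\pi$, and twist by an unramified character. So we assume that $\pi$ is supercuspidal and integral \cite[II.4.12]{Vig}. Then $\varphi_\pi$ is a lift of the parameter $\bar\varphi\in\Phi_k(G^*)$ of any constituent of its reduction.

Choose a minimal standard Levi subgroup $L$ such that $\bar\varphi$ comes from some $\bar\varphi_L\in\Phi_k(L)$. Then $\bar\varphi_L$ comes from no proper Levi subgroup of $L$. By Lemma \ref{noLevi} and Theorem \ref{rigid}, it is rigid. By Lemma \ref{lift} it has a lift $\varphi'\in\Phi_{\Ql}(L)$. By Lemma \ref{twist}, $\varphi_\pi$ is conjugate to a supercuspidal parameter $z\varphi'$ of $L$.

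The homomorphism $z$ corresponds to a character of $(L/L_{\mathrm{der}})(F)$, so $z\varphi'\in\Phi_{\Ql}(L)$ by (d). Being supercuspidal, it comes from no proper Levi subgroup. By Lemma \ref{noLevi} it is the parameter of a supercuspidal representation $\rho$ of $L(F)$.

For a general inner form, let $T\subset G^*$ be the maximal torus of a Borel subgroup, and let $Z_G$ be the center. Put $\widetilde G=G\times^{Z_G}T$ and $\widetilde G^*=G^*\times^{Z_G}T$. These groups satisfy (H) and have connected center, so $\widetilde G=\widetilde G^*_b$ for a basic $b$ \cite[10.4]{Kot}. The representation $\pi$ occurs in the restriction of an irreducible representation of $\widetilde G(F)$ \cite[\S2]{Tad}. Let $(\widetilde L,\widetilde\rho)$ be the pair attached to the latter. By (d), we may take $L=\widetilde L\cap G^*$ and any irreducible constituent $\rho$ of $\widetilde\rho|_{L(F)}$.
\end{proof}

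\begin{proof}[Proof of Corollary \ref{B}]
Let $\varphi$ be the parameter of an irreducible representation of an inner form, and let $(L,\rho)$ be as in Theorem \ref{A}. The representation of $G^*(F)$ induced from $\rho$ has constituents with parameter $\varphi$, so $\varphi\in\mf{Y}^+$. If $\varphi$ is not supercuspidal then $L\neq G^*$, and these constituents are not supercuspidal. The other direction of a) follows from (d).

Since $\varphi_\rho$ is supercuspidal, the component of $\varphi$ in $\mf{Y}$ consists of the images of the unramified twists of $\varphi_\rho$ \cite[\S5]{Hai}. These are the parameters of the representations induced from the unramified twists of $\rho$. This proves b). An element of $\mf{Z}^{st}$ acts on $\pi$ by its value at $\varphi_\pi$, so c) follows from b).
\end{proof}

\begin{Remark}\label{limits}
Our argument does not give Theorem \ref{C} with $\Ql$-coefficients. If the $\Ql$-sheaf $i_{b!}\pi$ is cuspidal, the constant terms of a lattice in $\pi$ are torsion, but we have not shown that they vanish. Theorem \ref{C} says that a counterexample to the conjecture, for a field satisfying (H), must have such $\ell$-torsion. The congruence in (H) is also essential to the method. Without it $H^2(W_F,k(2))=0$, and the class $d$ does not exist.
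\end{Remark}

\end{document}
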